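# The Liouville property for centered random walks on groups is not determined by the symmetric walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct two groups with four generators and a common Heisenberg quotient. On the first, a centered, non-degenerate, finitely supported random walk is Liouville if and only if its mean Lévy area vanishes. On the second, it is Liouville if and only if this area does not vanish. In particular, all Cayley graphs of the second group are non-Liouville, although the group carries a finitely supported Liouville walk.

**Résumé.** Nous construisons deux groupes de type fini sur lesquels la propriété de Liouville d'une marche centrée, non dégénérée et à support fini équivaut respectivement à la nullité et à la non-nullité de son aire de Lévy moyenne.

## 1. Introduction and summary

Let $F$ be the free product of the free group on $x,y,z$ and a group $\{1,b\}$ of order two. For $g\in F$, let $X(g)$ and $Y(g)$ be the exponent sums of $x$ and $y$. The *Lévy area* is the function $\operatorname{ar}$ which vanishes on the four generators and satisfies

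$$\operatorname{ar}(gh)=\operatorname{ar}(g)+\operatorname{ar}(h)+\tfrac12\big(X(g)Y(h)-Y(g)X(h)\big).$$

Thus $(X,Y,\operatorname{ar})$ is a homomorphism onto the discrete Heisenberg group. It factors through the wreath product

$$\Gamma:=(\mathbb Z^2\times\mathbb Z_2)\wr\mathbb Z,$$

which is the quotient of $F$ in which all conjugates of $x,z,b$ by powers of $y$ commute. We consider quotients $G$ of $F$ lying above $\Gamma$, and probability measures $\nu$ on $G$ with the following properties.

*Assumptions.*

(a) *The support of $\nu$ is finite and generates $G$ as a semigroup.*

(b) *The measure $\nu$ is centered, i.e. every homomorphism $G\to\mathbb R$ has mean zero.*

Set $\operatorname{ar}(\nu):=\sum_g\nu(g)\operatorname{ar}(g)$. We call $(G,\nu)$ *Liouville* if all bounded $\nu$-harmonic functions are constant.

*Remarks.*

By the entropy criterion [5, 13], $(G,\nu)$ is Liouville if and only if

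$$h(G,\nu):=\lim_n \frac{H(\nu^{*n})}n=\inf_n \frac{H(\nu^{*n})}n$$

vanishes, where $H$ is the Shannon entropy. Under our assumptions this is also equivalent to zero speed [14].

***Examples.***

(a) Symmetric walks. *Since $\operatorname{ar}(g^{-1})=-\operatorname{ar}(g)$, a symmetric measure is centered and has zero area.*

(b) One additional commutator. *Let $\mu_0$ be uniform on $1,b,x^{\pm1},y^{\pm1},z^{\pm1}$, and let $\mu_\varepsilon:=(1-\varepsilon)\mu_0+\varepsilon\delta_{xyx^{-1}y^{-1}}$ with $0<\varepsilon\le1/9$. This walk is a superposition of oriented cycles of length at most five, and $\operatorname{ar}(\mu_\varepsilon)=\varepsilon$.*

Centered walks resemble symmetric ones in many respects. On groups of polynomial growth they satisfy Gaussian estimates [1]. Mathieu [18] showed that walks made of cycles of bounded length satisfy the Carne–Varopoulos bound, and that they are recurrent exactly when their symmetrizations are. The latter fact lets one prove the Liouville property for all finitely supported walks on certain permutational wreath products [2].

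We ask whether such a comparison holds for the Liouville property in general. Suppose that all symmetric measures satisfying (a) are Liouville, or that none is. Must the centered measures behave in the same way? The answer is negative in both cases.

**Theorem 1.1.** *There exist quotients $G_0,G_1$ of $F$ lying above $\Gamma$ such that, for every measure $\nu$ satisfying Assumptions (a) and (b) on the respective group,*

$$(G_0,\nu)\text{ is Liouville}\iff\operatorname{ar}(\nu)=0,\qquad (G_1,\nu)\text{ is Liouville}\iff\operatorname{ar}(\nu)\ne0 .$$

Thus every simple random walk on $G_0$ has zero speed, while $\mu_\varepsilon$ has positive speed however small $\varepsilon$ is. On $G_1$ every simple random walk has positive speed, while $\mu_\varepsilon$ has zero speed.

Our question is the non-reversible counterpart of the stability problem, which compares two symmetric finitely supported measures (see [6, 8]). Stability holds for linear groups in positive characteristic [6] and fails for general graphs [3, 17]. For measures of infinite support, Forghani and Frisch [7] showed that the Liouville property is not preserved by convex combinations. To our knowledge, neither of the phenomena in Theorem 1.1 was known. The theorem is logically separate from the symmetric stability problem, because on each of our groups all symmetric measures behave alike.

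The proof has two ingredients:

- A *corrector function* on a cylinder shows that the area changes the ratio of the conductances of two kinds of wires.
- A linear *filter* transmits almost all or almost none of its input, depending on this ratio.

To describe the second, write $k[\mathbf t]:=k[t_1^{\pm1},t_2^{\pm1},t_3^{\pm1}]$ for a finite field $k$. All our fields contain $\mathbb F_4$, and vectors are rows. A *filter* over $k$ consists of:

- a finite alphabet $\mathcal A$, whose letters have type 1 or 2;
- a non-empty set $\mathcal S$ of *source letters* of type 1, with vectors $e_a\in k^E$ for $a\in\mathcal S$;
- matrices $M_a\in GL_E(k[\mathbf t])$ for $a\in\mathcal A$, with $M_a=I$ for $a\in\mathcal S$.

Put $e_{a^{-1}}:=e_a$ and $M_{a^{-1}}:=M_a^{-1}$. For a word $a_1\cdots a_n$ in $\mathcal A^{\pm}$, let $S_n$ be the number of indices with $a_i\in\mathcal S^\pm$. Let $R_n$ be the dimension over $k$ of the span of the vectors

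$$\varphi_i:=e_{a_i}M_{a_{i+1}}\cdots M_{a_n},\qquad a_i\in\mathcal S^{\pm}.\tag{1.1}$$

Let $P_\rho$ be the law on $\mathcal A^\pm$ with weights proportional to $1$ on type 1 and to $\rho$ on type 2. A random sequence of letters is *$\delta$-close to $P_\rho$* if the conditional law of each letter, given the preceding ones, is within $\delta$ of $P_\rho$ in total variation.

**Proposition 1.2.** *Let $0<\rho_0<\rho_1<\rho_2$, let $\eta>0$, and let $k$ be given. There exist a filter over a finite extension $k'$ of $k$ and a number $\delta>0$ such that every sequence which is $\delta$-close to $P_\rho$ satisfies:*

(a) $\limsup_n \mathbb E R_n/n\le\eta P_\rho(\mathcal S^\pm)$ *if* $0\le\rho\le\rho_0$;

(b) $\limsup_n \mathbb E(S_n-R_n)/n\le\eta P_\rho(\mathcal S^\pm)$ *if* $\rho_1\le\rho\le\rho_2$.

Several of our tools have precedents. Permutational wreath products and diagonal products are used to control entropy in [2, 4]. Correctors are classical [15], and the area drift appears in limit theorems on periodic graphs [12, 16]. The sensitivity of small hitting probabilities to conductances underlies [3]. Ranks are computed from cuts in random linear network coding [11], and a recursion like (A.3) describes entanglement growth in random circuits [19]. For background on how infinite supports change the Liouville property, see [9]; for the polynomial zero estimate in Section 4, see [10].

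Section 2 bounds the entropy of groups defined by labelled graphs. Section 3 treats the wires. In Section 4 we attach a filter to a labelled graph, and in Section 5 we iterate this operation. Proposition 1.2 is proved in Appendix A.

## 2. The entropy bounds for labelled graphs

For $m\ge8$, let $\mathcal M_m$ be the compact set of centered probability measures on $F$ which are supported on words of length at most $m$ and give mass at least $1/m$ to each of $1,b,x^{\pm1},y^{\pm1},z^{\pm1}$. We use the same symbol for a measure and its images in quotients of $F$.

A *base* is a transitive right $F$-set $\Omega\supset\mathbb Z$ such that $\Omega\setminus\mathbb Z$ is finite, $y$ acts on $\mathbb Z$ by $p\mapsto p+1$, $x$ and $z$ move finitely many points, and $b$ acts trivially. A base $\tilde\Omega\supset\Omega$ *extends $\Omega$ beyond $s$* if the two actions of the generators and their inverses agree at all points of $\Omega$, except possibly at integers larger than $s$.

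For $\nu\in\mathcal M_m$, consider the Markov chain which moves from $p$ to $pg$ with probability $\nu(g)$. It is irreducible and preserves counting measure. It is recurrent, since outside a finite set it is a mean-zero walk on $\mathbb Z$ with bounded steps. Hence

$$\text{an excursion from }0\text{ visits every point once in expectation.}\tag{2.1}$$

A *system* $\Xi$ consists of a base $\Omega$, a threshold $s\ge0$, a module $V=k[\mathbf t]^d$, a vector $e\in V$, and *labels* $\gamma(p,x),\gamma(p,y)\in GL_d(k[\mathbf t])$. All but finitely many labels are the identity. Integers larger than $s$ are fixed by $x,z$ and have identity labels. The group $F$ acts on $\Omega\times V$ by

$$(p,v)x=(px,v\gamma(p,x)),\qquad (p,v)y=(py,v\gamma(p,y)),$$

$$(p,v)z=(pz,v),\qquad (p,v)b=(p,v+\mathbf 1_{\{p=0\}}e).$$

Every path in $\Omega$ thereby has a label, which is an affine map of $V$. Let $G(\Xi)$ be the image of $F$ in $\Gamma\times\operatorname{Sym}(\Omega\times V)$.

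The *core* consists of $\Omega\setminus\mathbb Z$ and an integer interval, containing $0$ and ending at $s+1$, which includes all integers moved by $x$ or $z$ and all integer endpoints of edges with non-identity labels. In an extension beyond $s$, we give the new edges identity labels.

We generate the steps as follows. With probability $2\min\{\nu(1),\nu(b)\}$ a step is *free* and equals $b^\xi$ for a fair bit $\xi$. Otherwise it is drawn from the remainder of $\nu$. The *control* consists of all this information except the bits. A free step taken at $0$ is a *slot*.

Given the control, the label of a path has a fixed linear part, and its translation part is an $\mathbb F_2$-affine function of the bits in the slots. The rank of this function is the *rank of the path*. Each slot contributes one vector, so the rank counts the slots whose vector is outside the span of the vectors of later slots. Consequently,

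$$\kappa(\tilde\Omega):=\lim_{t\to\infty}t^{-1}\,\mathbb E\,\operatorname{rank}(\text{first }t\text{ excursions from }0\text{ in }\tilde\Omega)$$

exists. It is the probability that the first step is a slot whose vector is outside the span of all later ones, the vectors being transported to a common time by the linear parts. Let $\kappa(\Xi,\nu)$ be the infimum of $\kappa(\tilde\Omega)$ over all extensions beyond $s$, including $\Omega$ itself.

**Lemma 2.1.** *Let $\nu\in\mathcal M_m$, and let $\gamma_t$ be the label of the first $t$ excursions from $0$ in $\Omega$. Then $h(\Gamma,\nu)=0$, and for every $t\ge1$,*

$$\kappa(\Xi,\nu)\log2\le h(G(\Xi),\nu)\le H(\gamma_t)/t.$$

**Proof.** Drive the paths from all $p\in\Omega$ by the same $n$ steps. At each time exactly one path is at $0$, so different paths use disjoint sets of bits. The position of the walk in $G(\Xi)$ determines all their labels. Its entropy, given the control, is therefore at least $\log2$ times the expected sum of their ranks. Each step contributes to this sum with probability at least $\kappa(\Omega)$. This proves the lower bound.

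By Kolmogorov's inequality, with probability $1-o(1)$ all prefixes of the word traced by the walk satisfy $|Y|\le n^{2/3}$. The complementary event contributes $o(n)$ to the entropy. On the main event, the image in $\Gamma$ takes at most $\exp(O(n^{2/3}\log n))$ values, whence $h(\Gamma,\nu)=0$.

On this event, paths starting outside a fixed set $\Omega_n$ of size $O(n^{2/3})$ miss the core. They are determined by the image in $\Gamma$ and have identity labels. The endpoints of the other paths have entropy $O(n^{2/3}\log n)$. It remains to bound the entropy of their labels.

Cut the path from $p\in\Omega_n$, continued indefinitely, at its first visit to $0$ and at every $t$-th visit thereafter. Let $N_p$ be the number of cuts up to time $n$. The labels of the blocks between cuts are independent copies of $\gamma_t$, and $\{N_p\ge i\}$ is independent of the $i$-th block. By Wald's identity, $N_p$ and the first $N_p$ block labels have joint entropy at most

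$$\log(n+2)+\mathbb EN_p\,H(\gamma_t).$$

The number of non-identity factors in a block, or in the piece before the first cut, has an exponential tail, uniformly in $p$. Hence the initial piece and the unfinished last block are described by words of expected length $O(\log n)$ over a finite alphabet. They add $O(\log n)$ to the entropy. Since $\sum_{p\in\Omega_n}N_p\le(n+1)/t+|\Omega_n|$, the upper bound follows. □

## 3. The corrector function on a cylinder

Fix $m$, an integer $w\ge1$ and $\tau\in\mathbb R$. For large even $W$, identify $\mathbb Z_W$ with the integers in $(-W/2,W/2]$. A *wire* is an action of $F$ on $\mathbb Z\times\mathbb Z_W$ in which $z,b$ act trivially and

$$(u,v)x=(u+f(v),v),\qquad (u,v)y=(u+\theta\mathbf 1_{\{v=W/2\}},\,v+1).$$

Such an action factors through $\Gamma$. We use two wires:

- the *straight wire*, with $f(v)=\mathbf 1_{\{|v|>w\}}$ and $\theta=\lfloor\tau W\rfloor$;
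- the *sheared wire*, with $f(v)=\operatorname{sign}(v)\mathbf 1_{\{w<|v|<W/2\}}$ and $\theta=0$.

Let $U(v,g)$ be the increment of $u$ when $g$ is applied at height $v$. The map $g\mapsto\sum_vU(v,g)$ is a homomorphism, so it has mean zero under $\nu\in\mathcal M_m$. The height performs an irreducible walk with uniform stationary law. Hence there is a *corrector function* $\chi$ on $\mathbb Z_W$, unique up to a constant, which makes $u+\chi(v)$ a martingale. Define the *conductance* of the wire by

$$c(\nu):=\sum_{v}\sum_g\nu(g)\big(U(v,g)+\chi(v+Y(g))-\chi(v)\big)^2 .$$

Write $\sigma_{xy}$ and $\sigma_{yy}$ for the $\nu$-means of $XY$ and $Y^2$, and put

$$q_\nu(\tau):=\sum_g\nu(g)\big(X(g)+\tau Y(g)\big)^2,\qquad \tau_\nu:=\frac{2\operatorname{ar}(\nu)-\sigma_{xy}}{\sigma_{yy}}.$$

Then $q_\nu\ge2/m$ and $\sigma_{yy}\ge2/m$. Completing the square gives

$$q_\nu(\tau_\nu)=\min_\tau q_\nu(\tau)+\frac{4\operatorname{ar}(\nu)^2}{\sigma_{yy}}.\tag{3.1}$$

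**Lemma 3.1.** *As $W\to\infty$, uniformly in $\nu\in\mathcal M_m$, the ratio $c(\nu)/W$ tends to $q_\nu(\tau)$ for the straight wire and to $q_\nu(\tau_\nu)$ for the sheared wire.*

**Proof.** Define an approximate corrector $\chi_0$ by

$$\chi_0(v+1)-\chi_0(v)=\begin{cases}\theta/W-\theta\mathbf 1_{\{v=W/2\}}&\text{for the straight wire,}\\ \tau_\nu f(v)&\text{for the sheared wire.}\end{cases}$$

The increments of $u+\chi_0(v)$ are bounded uniformly in $W$. For the straight wire they equal $X+(\theta/W)Y$, except on an interval of bounded length around $0$. For the sheared wire they equal $\pm(X+\tau_\nu Y)$, except on two such intervals around $0$ and $W/2$. Thus their mean $D(v)$ vanishes outside these intervals.

We claim that $D$ sums to zero on each interval. For the straight wire this follows from $\sum_vD(v)=0$. For the sheared wire, near either interval $f$ is a constant plus a linear combination of translates of $\mathbf 1_{\{v\ge0\}}$. Constants produce no drift. For $f=\mathbf 1_{\{v\ge0\}}$ on $\mathbb Z$ and $n>m$, the increments under $g$, summed over $|v|\le n$, equal

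$$(n+1)(X+\tau_\nu Y)+\Big(\frac{XY}2-\operatorname{ar}\Big)+\tau_\nu\frac{Y(Y-1)}2 .$$

Here $XY/2-\operatorname{ar}$ is the sum of the signed heights of the $x$-steps of $g$. The mean of this expression is zero by the definition of $\tau_\nu$, which proves the claim.

Put $\psi:=\chi-\chi_0$. Multiplying the equation for $\psi$ by $\psi$ and summing over $v$, we obtain

$$\mathcal E:=\tfrac12\sum_{v,g}\nu(g)\big(\psi(v+Y(g))-\psi(v)\big)^2=\sum_vD(v)\psi(v)\le C\|\nabla\psi\|_2,$$

where the inequality uses the claim. Since $\mathcal E\ge\|\nabla\psi\|_2^2/m$, it follows that $\mathcal E=O(1)$. Replacing $\chi$ by $\chi_0$ therefore changes $c(\nu)^{1/2}$ by $O(1)$, and the lemma follows. □

We now attach wires to the base $\Omega$ of a system. Take an integer $j>s$, a large integer $\ell$, and a finite alphabet $\mathcal A$ with one of the two wires assigned to each letter. Let $\mathbb T_a=\mathbb Z_\ell\times\mathbb Z_W$ be the quotient of the wire of $a$, and let $c_a$ be the conductance of that wire. We take $W$ so large that $c_a\ge1$.

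Add these tori to $\Omega$, and let $z$ permute $j$ and their origins cyclically. The result is a base $\Omega'$ extending $\Omega$ beyond $s$.

A path *spells* a word as follows. During a stay in $\mathbb T_a$, lift the first coordinate to $\mathbb Z$, and keep a reference level which is initially $0$. When the coordinate gets at least $\ell$ above or below the reference, record $a$ or $a^{-1}$, respectively, and move the reference by $\pm\ell$. Whenever the path is at the origin, the coordinate equals the reference.

**Lemma 3.2.** *Let $\ell\to\infty$, with all other data fixed. The following hold uniformly over $\nu\in\mathcal M_m$ and over all extensions of $\Omega'$ beyond $j$.*

(a) *An excursion from $0$ spells each of the one-letter words $a$ and $a^{-1}$ with probability $(c_a+o(1))/(2\ell)$. It spells at least $n$ letters with probability at most $(C/\ell)^n$.*

(b) *The letters spelled by the chain are $o(1)$-close to the law with weights proportional to $c_a$.*

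**Proof.** From a point at bounded distance from $0$, the chain hits $0$ in boundedly many steps with probability bounded below. Hence the number of visits to a ball of fixed radius during an excursion has bounded second moment.

Fix $a$. Add up the increments of the first coordinate made in $\mathbb T_a$, and add $\chi$ evaluated at the current position, with $\chi:=0$ outside $\mathbb T_a$. This process has bounded increments. Its drift vanishes except within distance $m$ of the origin of $\mathbb T_a$. During an excursion it therefore equals a martingale plus an error whose supremum is bounded in $L^2$. By (2.1), the martingale has variance $\ell c_a+O(1)$ at the end of the excursion.

Let $Z_a$ be the number of letters $a$ minus the number of letters $a^{-1}$ in the excursion. The process ends at $\ell Z_a$, so $\mathbb EZ_a^2=(c_a+o(1))/\ell$. By Doob's inequality, a letter is recorded with probability $O(1/\ell)$.

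By (2.1) again, $\ell\,\mathbb EZ_a$ is the $\nu$-mean of the sum, over all starting points, of the increment of the first coordinate made in $\mathbb T_a$. This sum is a homomorphism $F\to\mathbb Z$. Hence $\mathbb EZ_a=0$.

At the end of a step in which a letter is recorded, the first coordinate is at bounded distance from the reference. An excursion from $0$ reaches any such state with probability bounded below. Therefore, from such a state, another letter is recorded before hitting $0$ with probability $O(1/\ell)$.

This gives the tail bound in (a). Up to $O(\ell^{-2})$, the quantities $\mathbb EZ_a$ and $\mathbb EZ_a^2$ are thus the difference and the sum of the two probabilities in (a), which proves (a). Part (b) follows from (a) and the strong Markov property at the next visit to $0$. □

## 4. The construction of the extension

Call two compact sets $\mathcal P,\mathcal B\subset\mathcal M_m$ *separated* if, for some $\tau$, the minimum of $q_\nu(\tau_\nu)/q_\nu(\tau)$ over one of them exceeds its maximum over the other.

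**Proposition 4.1.** *Let $\mathcal P,\mathcal B$ be separated. For every system $\Xi$, every $w\ge1$ and every $\varepsilon>0$, there is a system $\Xi'$ such that:*

(a) *$G(\Xi')$ and $G(\Xi)$ have the same relations of length at most $w$;*

(b) *$\kappa(\Xi',\nu)\ge\kappa(\Xi,\nu)-\varepsilon$ for all $\nu\in\mathcal P$;*

(c) *$h(G(\Xi'),\nu)\le\varepsilon$ for all $\nu\in\mathcal B$.*

**Proof.** By Lemma 3.1, we can fix $W$ and number the two wires so that their conductances satisfy

$$\rho:=c_2/c_1\in[0,\rho_0]\ \text{ on }\mathcal B,\qquad \rho\in[\rho_1,\rho_2]\ \text{ on }\mathcal P,$$

for some $0<\rho_0<\rho_1<\rho_2$. Both conductances are bounded above and below on $\mathcal M_m$.

Take the filter of Proposition 1.2, with $\eta$ to be chosen later. Form $\Omega'$ with $j:=s+2w+3$, giving each letter the wire of its type. Constants $C$ below may depend on $\Xi,m,W,\varepsilon$, but **not on $\eta$, the filter or $\ell$**. We take $\ell$ large in terms of the filter.

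Put $\pi:=|\mathcal S|/\ell$, and let $\bar n$ be the expected number of letters per excursion. By Lemma 3.2, the letters are $\delta$-close to $P_\rho$, and

$$\bar nP_\rho(\mathcal S^\pm)\le C\pi,\qquad \mathbb P(\text{an excursion contains a source letter})\ge\pi/C.\tag{4.1}$$

This holds in every extension of $\Omega'$ beyond $j$.

*Step 1: Reduction to a finite field.* Let $\Sigma$ consist of the identity, the labels of $\Xi$, their inverses, and the translation by $e$. Count as a *factor* each slot and each other use of a non-identity element of $\Sigma$. By (2.1), the expected number of factors per excursion is at most $C$.

The source letters cut a path into *bursts*. Call a burst *long* if it contains more than $N$ factors. Consider an excursion with $n_0$ excursions on either side. It can be a slot in a long burst only if one side has no source letter, or if these $2n_0+1$ excursions contain more than $N$ factors. This has probability at most

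$$2e^{-n_0\pi/C}+C(2n_0+1)/N.$$

Hence we can choose $n_0$, and then $N$ with $w\le N\le C/\pi$, so that slots in long bursts occur at mean rate at most $\varepsilon/2$ per excursion.

Two distinct elements of $\Sigma^N$ differ in some entry by a non-zero Laurent polynomial whose exponents are $O(N)$. For a finite field $k''\supset k'$, such a polynomial vanishes on a fraction at most $CN/(|k''|-1)$ of $(k''^\times)^3$. There are at most $|\Sigma|^{2N}$ pairs. We can therefore choose $k''$ and a point of $(k''^\times)^3$ such that evaluation at this point is injective on $\Sigma^N$, and

$$\log|k''|\le C/\pi+\log|k'|\le 2C/\pi.\tag{4.2}$$

The last inequality holds for large $\ell$.

*Step 2: The new system.* Its base is $\Omega'$, its threshold is $j$, and its module is

$$V':=k''[\mathbf t]^d\oplus\big(k''[\mathbf t]^d\otimes_{k''[\mathbf t]}k''[\mathbf t]^E\big).$$

The old labels and the vector $e$ are evaluated as in Step 1 and act on the first summand. For $a\in\mathcal A$, define a linear map $g_a$ by

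$$(v,\varphi)g_a:=\begin{cases}(v,\ \varphi+v\otimes e_a)&\text{if }a\in\mathcal S,\\ (v,\ \varphi(I\otimes M_a))&\text{otherwise.}\end{cases}$$

An edge of $\mathbb T_a$ whose lift changes the first coordinate from $u$ to $u'$ receives the label $g_a^{\lfloor u'/\ell\rfloor-\lfloor u/\ell\rfloor}$. The label of a complete stay in a torus is then the product of the letters spelled there.

Consequently, for $v_0\in k''^d$, the label of $t$ excursions maps $(v_0,0)$ to

$$\Big(v_{\rm end},\ \sum_iv_i\otimes\varphi_i\Big).\tag{4.3}$$

Here $v_i\in k''^d$ is the first component at the time of the source letter $a_i$, and $\varphi_i$ is given by (1.1).

Let $S$ and $R$ be the quantities $S_n$ and $R_n$ for the word spelled by these excursions. The map $(v_i)\mapsto\sum_i v_i\otimes\varphi_i$ has rank $dR$ over $k''$. Both $R_n$ and $S_n-R_n$ change by at most one per letter, and the number of letters, divided by $t$, tends to $\bar n$ in $L^1$. Thus Proposition 1.2, (4.1) and (4.2) give

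$$\limsup_{t\to\infty}\frac{\log|k''|}{t}\,\mathbb ER\le C\eta\quad\text{on }\mathcal B,\qquad \limsup_{t\to\infty}\frac{\log|k''|}{t}\,\mathbb E(S-R)\le C\eta\quad\text{on }\mathcal P.\tag{4.4}$$

*Step 3: Proof of (b).* Work in any extension of $\Omega'$ beyond $j$. This is also an extension of $\Omega$ beyond $s$. Fix the control and take $v_0=0$.

Suppose that two choices of bits agree in all long bursts and give the same sequence $((v_i),v_{\rm end})$. In any other burst, the two old labels have the same linear part, and their evaluations agree at one vector. The evaluations therefore coincide. By injectivity on $\Sigma^N$, so do the old labels.

Hence the rank of the map from the bits to $((v_i),v_{\rm end})$ is at least the old rank minus the number of slots in long bursts. Passing to (4.3) loses at most $d(S-R)\log_2|k''|$ further dimensions over $\mathbb F_2$. By Step 1 and (4.4), the total loss per excursion is at most $\varepsilon/2+C\eta$.

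*Step 4: Proof of (c).* The spelled word determines the linear action of the label on the second summand. The label is therefore determined by this word and the images of $(0,0)$ and the $d$ basis vectors of the first summand. Given the word, each image takes at most $|k''|^{d(R+1)}$ values, by (4.3). The word has entropy at most $(1+t\bar n)\log(2|\mathcal A|+1)$. Lemma 2.1 and (4.4) yield

$$h(G(\Xi'),\nu)\le\bar n\log(2|\mathcal A|+1)+C\eta .$$

Choose $\eta$ so that $C\eta\le\varepsilon/2$ here and in Step 3. With the filter now fixed, $\bar n=O(1/\ell)$. Thus (b) and (c) hold for large $\ell$.

*Step 5: Proof of (a).* Every relation of either group is a relation of $\Gamma$. Let $g$ be a relation of $\Gamma$ of length at most $w$, and consider the paths it traces.

Paths meeting the old core are the same in both bases. Their old labels lie in $\Sigma^N$, so they are trivial exactly when their evaluations are.

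All other paths are closed and have identity labels. This is clear for paths on the plain part of $\mathbb Z$. For paths in a single torus which avoid its origin, it holds because the wire action factors through $\Gamma$.

A path meeting $j$ or an origin stays where $x$ acts trivially and all labels are the identity. This neighbourhood is a piece of $\mathbb Z_{|\mathcal A|+1}\times\mathbb Z$, on which $y$ shifts the second coordinate and $z$ rotates level zero. That action also factors through $\Gamma$. Hence $g$ is a relation of $G(\Xi')$ exactly when it is one of $G(\Xi)$. □

## 5. Proof of the main theorem

**Lemma 5.1.** *Let $(\mathcal P_i)$ and $(\mathcal B_j)$ be sequences of compact sets, each contained in some $\mathcal M_m$, such that every pair $\mathcal P_i,\mathcal B_j$ is separated. There is a quotient $G$ of $F$ lying above $\Gamma$ with $h(G,\nu)>0$ on $\bigcup_i\mathcal P_i$ and $h(G,\nu)=0$ on $\bigcup_j\mathcal B_j$.*

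**Proof.** We may assume that each $\mathcal B_j$ occurs infinitely often. For $\nu\in\mathcal M_m$, the entropy of $\nu^{*n}$ on a quotient of $F$ depends only on its relations of length at most $2mn$.

Fix $i$. Let $\Xi_0$ have base $\mathbb Z$, with $x,z$ acting trivially, and let $V=\mathbb F_4[\mathbf t]$ and $e=1$. Its only non-identity labels are $\gamma(l(i+1),x)=t_l$ for $l=1,2,3$, and its threshold is $3(i+1)$. A path of length at most $i$ meets at most one of these three points and $0$. Hence $G(\Xi_0)$ and $\Gamma$ have the same relations of length at most $i$.

In any extension, the exponents of the linear part of the label, observed after successive excursions, form a random walk on $\mathbb Z^3$. Its step law gives mass at least $c>0$ to each of the six unit vectors, uniformly over extensions and over $\mathcal P_i$. Its characteristic function $\phi$ thus satisfies $\operatorname{Re}(1-\phi(\vartheta))\ge c'|\vartheta|^2$ on $[-\pi,\pi]^3$. So its Green function is uniformly bounded, and its escape probability is uniformly positive. Distinct monomials are linearly independent, and therefore

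$$\kappa_0:=\inf_{\nu\in\mathcal P_i}\kappa(\Xi_0,\nu)>0.$$

Put $\varepsilon_j:=2^{-j-1}\kappa_0$. Obtain $\Xi_j$ from $\Xi_{j-1}$ by Proposition 4.1, applied to $\mathcal P_i,\mathcal B_j,\varepsilon_j$ and $w_j$. The increasing sequence $w_j$ starts at $w_1=i$ and is chosen as follows.

The functions $\nu\mapsto H(\nu^{*n})/n$ on $G(\Xi_j)$ are continuous and decrease along powers of two. By compactness, there is $n_j$ with $H(\nu^{*n_j})\le2\varepsilon_jn_j$ for all $\nu\in\mathcal B_j$. Take $w_{j+1}>w_j$ so large that this inequality involves only relations of length at most $w_{j+1}$.

Let $G^{(i)}$ be the quotient of $F$ by the words which are relations of $G(\Xi_j)$ for all large $j$. It lies above $\Gamma$ and agrees with $\Gamma$ on relations of length at most $i$. On $\mathcal B_j$ we have $h(G^{(i)},\nu)\le2\varepsilon_j$. Since each set is repeated, this entropy is zero.

For $\nu\in\mathcal P_i$ and fixed $n$, the entropy of $\nu^{*n}$ on $G^{(i)}$ equals that on $G(\Xi_j)$ for large $j$. By Lemma 2.1, it is at least $n(\kappa_0/2)\log2$. Hence $h(G^{(i)},\nu)>0$.

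Let $G$ be the image of $F$ in $\prod_iG^{(i)}$. It maps onto every $G^{(i)}$, so its entropy is positive on $\bigcup_i\mathcal P_i$.

Let $\nu\in\mathcal B_j\subset\mathcal M_m$, and fix $n$. The image of $F$ in $\prod_{i>2mn}G^{(i)}$ has the same relations of length at most $2mn$ as $\Gamma$. The finitely many other factors have zero entropy. By subadditivity,

$$h(G,\nu)\le H_\Gamma(\nu^{*n})/n,$$

and the right side tends to zero by Lemma 2.1. □

**Proof of Theorem 1.1.** For $m\ge8$ and $\tau\in\mathbb Q$, consider the compact sets

$$\mathcal Z_m:=\{\nu\in\mathcal M_m:\operatorname{ar}(\nu)=0\},\qquad \mathcal N_{m,\tau}:=\{\nu\in\mathcal M_m:q_\nu(\tau_\nu)\ge(1+1/m)\,q_\nu(\tau)\},$$

discarding the empty ones. By (3.1), on $\mathcal Z_m$ we have $q_\nu(\tau_\nu)\le q_\nu(\tau)$ for every $\tau$. Thus every set of the first kind is separated from every set of the second kind. Also by (3.1), the sets of the second kind cover the measures in $\bigcup_m\mathcal M_m$ with non-zero area.

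Apply Lemma 5.1 with the $\mathcal Z_m$ as the sets $\mathcal B_j$ and the $\mathcal N_{m,\tau}$ as the sets $\mathcal P_i$. This gives $G_0$. Exchanging the roles gives $G_1$.

Finally, let $\nu$ satisfy Assumptions (a) and (b) on one of these groups, and put $\nu':=((\delta_1+\nu)/2)^{*n}$. Laziness preserves harmonic functions, and a convolution power multiplies $h$ by $n$. So $\nu'$ is Liouville exactly when $\nu$ is. Since $\nu$ is centered, $\operatorname{ar}(\nu')=(n/2)\operatorname{ar}(\nu)$.

For large $n$, the measure $\nu'$ charges the eight elements $1,b,x^{\pm1},y^{\pm1},z^{\pm1}$, which are distinct already in $\Gamma$. It therefore lifts to a measure in some $\mathcal M_m$, and the theorem follows. □

## Appendix A. The construction of the filter

We prove Proposition 1.2. The notation introduced here is local to this appendix.

The idea is to let gates act on a line of registers at $K$ different scales. Two complementary gates in quick succession transport information, and these contributions add up over the scales. Isolated gates contribute only $o(K)$ in total. The frequency of quick successions is very sensitive to $\rho$.

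### A.1. A rare event

Consider a walk on $\{0,\dots,L\}$ with uniform initial position. It jumps to each neighbour at rate $\rho$ and is killed at rate $1$. While at $0$ it produces marks of kind $0$ at rate $1$, and while at $L$ it produces marks of kind $1$ at rate $1$. Let $N_0,N_1$ be the numbers of marks.

Define $\theta_0>\theta_1>1$ by $\theta_i+\theta_i^{-1}=2+1/\rho_i$. Up to hitting $L$, the function $l\mapsto\theta_i^{l+1}+\theta_i^{-l}$ is superharmonic for the killed walk if $\rho\le\rho_i$, and subharmonic if $\rho\ge\rho_i$. Hence the probability of reaching $L$ from $0$ is at most $2\theta_0^{-L}$ if $\rho\le\rho_0$, and at least $\theta_1^{-L}$ if $\rho\ge\rho_1$.

From any point, the expected number of marks of either kind is at most one. Summing over pairs of marks in their two possible orders gives

$$\mathbb E N_0N_1\le\alpha:=4\theta_0^{-L}\qquad(\rho\le\rho_0).$$

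Starting at $0$, marking, crossing and marking again gives

$$\mathbb P(N_0N_1\ge1)\ge\beta:=\frac{\theta_1^{-L}}{(L+1)(\rho_2+2)^2}\qquad(\rho_1\le\rho\le\rho_2).$$

Since $\alpha/\beta\to0$ as $L\to\infty$, we can choose $L$, then $K$, and then a rational $\lambda\in[K\beta/32,K\beta/16]$ such that

$$K\alpha+4K^{3/4}\le\eta\lambda/2.\tag{A.1}$$

### A.2. The letters

Put $b_i:=16^i$ for $1\le i\le K$, and $D:=6b_K$. For $\epsilon=0,1$, define the *cut sets*

$$C_i^\epsilon:=\{j\in\{0,\dots,D\}:\operatorname{dist}(j,\ b_i\mathbb Z+\epsilon b_i/2)\le b_i/8\}.$$

The distance between $C_i^0$ and $C_i^1$ is at least $b_i/4$.

Let $\mathcal C$ be the graph with a hub and vertices $(i,l)$, where $1\le i\le K$ and $0\le l\le L$. A *spoke* joins each $(i,l)$ to the hub, and a *rim edge* joins $(i,l)$ to $(i,l+1)$ for $l<L$.

At each vertex sits a *unit*. It has *registers* $X_j\in k'[\mathbf t]$ for $-J<j\le D$, and *sinks* $\Sigma_j\in k'[\mathbf t]^2$ for $1\le j\le D$. These are the $E$ coordinates of the filter.

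Fix $\varpi:=(1,\omega)$ with $\omega\in\mathbb F_4\setminus\mathbb F_2$. A cut set $C$ divides the registers into blocks $(a,c]$, where $a<c$ are consecutive in $C\cup\{-J\}$, and a last block $(\max C,D]$. A *gate* with cut set $C$ applies an invertible matrix over $k'$ to each block except the last. For $j$ in the last block, it adds $X_j\varpi$ to $\Sigma_j$. We call these values $X_j$ *outputs*.

Let $v_1,v_2,v_3$ be the non-zero vectors of $\mathbb F_2^2$, and let $\langle\cdot,\cdot\rangle$ be the standard alternating form. The *shuffles*

$$\sigma_l:v\mapsto v+t_1\langle v,v_l\rangle v_l$$

are involutions. We have $\langle\varpi,v_l\rangle\ne0$, and $\langle v_l,v_{l'}\rangle=1$ for $l\ne l'$. Therefore a reduced product of $n$ shuffles maps $\varpi$ to a vector of degree exactly $n$ in $t_1$.

With $\zeta_i:=1/((L+1)b_i)$, the operations occur at the following rates.

| Operation | Rate |
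|---|---|
| Exchange the units at the ends of a given spoke to $(i,l)$ | $\zeta_i$ |
| Exchange the units at the ends of a given rim edge of index $i$ | $\rho\zeta_i$ |
| Gate with cut set $C_i^0$ on the unit at $(i,0)$ | $\zeta_i$ |
| Gate with cut set $C_i^1$ on the unit at $(i,L)$ | $\zeta_i$ |
| Source letter | $\lambda$ |
| Apply a given shuffle to all sinks | $\Lambda\in\mathbb N$ |

The block matrices of a gate are independent and uniform. The vector $e_a$ of a source letter is uniform among the $k'$-vectors supported on the registers $-J<j\le0$ of the unit at the hub.

At $\rho=1$ all rates are rational, and each distribution is invariant under inversion. By repeating letters, we obtain an alphabet whose law $P_\rho$ describes these operations. The rim exchanges are the letters of type 2. The parameters $\Lambda,k',J$ will be chosen in A.5.

### A.3. The rank profile

Let each source letter add $\xi e_a$ to the state, where $\xi$ is a new variable over $k'$. Then $R_n$ is the rank of the map from these variables to the final state. Registers and outputs are $k'$-linear forms in the variables, and different units involve different variables.

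Follow one unit. For $-J\le j\le D$, let $r(j)$ be the dimension of the span of its outputs so far and its registers with index larger than $j$. The function $r$ is non-increasing and 1-Lipschitz; we interpolate it linearly.

A source letter leaves $r$ unchanged on $[0,D]$. A gate leaves $r$ unchanged on $C\cup\{-J\}$. No operation decreases $r(D)$ or $r(-J)$.

Let $Z_n$ be the reduced product of the shuffles among the first $n$ letters. Call a gate a *collision* if a later gate occurs at the same value of the length $|Z|$. Let $\mathrm{Col}_n$ be the number of collisions within the first $n$ letters. Then

$$\sum_{\rm units}r(-J)-D\,\mathrm{Col}_n\le R_n\le\sum_{\rm units}r(-J).\tag{A.2}$$

The upper bound is immediate. For the lower bound, multiply all final sinks by $Z_n^{-1}$. An output at time $i$ then appears with the vector $\varpi Z_i^{-1}$, which has degree $|Z_i|$. Once the outputs at collisions are known, the remaining outputs can be recovered, because their vectors have distinct degrees.

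Call a gate *generic* if the new profile satisfies

$$r'(j)=\min\Big\{r(-J),\ \min_{c\in C}\big(r(c)+(c-j)_+\big)\Big\}\qquad(j=0,\dots,D).\tag{A.3}$$

Given the past, a uniform gate is generic with probability at least $1-2(D+1)/|k'|$.

Indeed, (A.3) always holds on the last block and on $C$. For $j$ inside a block $(a,c]$, it says that $c-j$ random combinations of the block registers have maximal rank in a quotient space of dimension $r(a)-r(c)$. A uniform rectangular matrix fails to have maximal rank with probability at most $1/(|k'|-1)$. Conditioning the combinations to be independent increases this bound to at most $2/|k'|$. Note that a generic gate does not decrease $r$ on $[0,D]$.

### A.4. Proof of part (a)

First let the letters be independent with law $P_\rho$, where $\rho\le\rho_0$, and run them in continuous time at the stated rates. Follow one unit, using as clock the time $u$ that it spends at the hub.

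Its excursions into the $i$-th path form independent Poisson processes of rates $1/b_i$. The numbers of gates of the two kinds in an excursion are distributed as $(N_0,N_1)$. Give an excursion the *target* $b_i\mathbb Z$ if $N_0\ge1$, and the target $b_i\mathbb Z+b_i/2$ otherwise.

Conditionally on all excursions, define random functions $y_K,\dots,y_1$ in this order, with $y_i(0)=0$. At the time $u$ of an excursion of index $i$, choose $y_i(u)\in(-b_i,b_i)$, with conditional mean zero, so that

$$D/2+\sum_{l\ge i}y_l(u)\quad\text{belongs to the target.}$$

This is possible by randomizing between the at most two admissible values. Interpolate $y_i$ linearly between these times, and put $Y:=D/2+\sum_iy_i$. Then $Y\in[b_K,5b_K]$.

Since $1+\sum_{l<i}b_l\le b_i/8$, at an excursion of index $i$ both integers adjacent to $Y$ lie in the cut set corresponding to the target. Gates of that kind do not change $r(Y)$.

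There are at most $N_0N_1$ gates of the other kind. Each raises $r(Y)$ by at most $b_i$, because its cut set has a point in $[Y,Y+b_i]$. These increases have expected total at most $K\alpha$ per unit of time. All other increases of $r(Y)$ are bounded by the total variation of $Y$.

Call a gap between consecutive excursions of index $i$ *short* if its length is less than $K^{-1/4}b_i$. Short gaps occur at rate at most $K^{-1/4}/b_i$, and $y_i$ varies by at most $2b_i$ on each. Their total contribution is at most $2K^{3/4}$ per unit of time.

On the other gaps, $|y_i'|\le2K^{1/4}$. At a fixed time, and given the excursions, these truncated slopes are martingale differences as $i$ decreases. Their sum therefore has mean absolute value at most $2K^{1/4}\sqrt K$.

Since $r(-J)\le r(Y)+J+D$, it follows from (A.1) that $\mathbb E\,r(-J)$ grows at rate at most $\eta\lambda/2$ in hub time. Each unit spends an asymptotic fraction $1/|\mathcal C|$ of real time at the hub, and $r(-J)$ is monotone and grows by at most one per source letter. Summing over the units in (A.2), we obtain

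$$\limsup_n\mathbb ER_n/n\le\tfrac12\eta P_\rho(\mathcal S^\pm).$$

Thus, for each $\rho\in[0,\rho_0]$, some $T$ satisfies $\mathbb ER_T<\eta TP_\rho(\mathcal S^\pm)$. This strict inequality persists for nearby $\rho$ and, if $\delta$ is small, for the conditional law of any $T$ consecutive letters of a $\delta$-close sequence. The rank of a word is at most the sum of the ranks of its consecutive pieces. Compactness of $[0,\rho_0]$ now proves (a), for any choice of $\Lambda,k',J$ and all sufficiently small $\delta$.

### A.5. Proof of part (b)

Let $\rho\in[\rho_1,\rho_2]$, and let the letters be $\delta$-close to $P_\rho$.

*Collisions.* Let $p$ be the supremum over these $\rho$ of the $P_\rho$-probability of a letter which is not a shuffle. For large $\Lambda$, both $p$ and $P_\rho(\mathcal S^\pm)$ are of order $1/\Lambda$.

If $\delta\le p$ and $p$ is small, then $|Z_n|$ has increments bounded by one and conditional drift at least $1/4$. By Azuma's inequality, its expected number of future visits to its present value is bounded by an absolute constant. Hence $\mathbb E\,\mathrm{Col}_n\le Cp^2n$. Fix $\Lambda$ so that $CDp^2\le\eta P_\rho(\mathcal S^\pm)/4$ throughout $[\rho_1,\rho_2]$.

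*The backlog.* For one unit, put

$$\Phi:=\min_{0\le j\le D}\big(r(j)+j/2\big),\qquad Q:=r(-J)-\Phi .$$

Then $Q\ge r(-J)-r(0)\ge0$. A source letter raises $Q$ by at most one, and a generic gate does not raise it. Since $r(D)\le\Phi\le r(D)+D/2$, no letter raises $Q$ by more than $D$.

By (A.3), after a generic gate with cut set $C$,

$$r'(j)+j/2\ge\min\{r(-J),\ \Phi+\operatorname{dist}(j,C)/2\}.$$

Apply (A.3) once more. Two successive generic gates with cut sets $C_i^0$ and $C_i^1$, in either order, replace $Q$ by at most $(Q-b_i/8)_+$.

Consider a window of $T$ letters. Let $A$ be the number of source letters acting on the unit. Let $G$ be the sum of $b_i/8$ over its complete excursions in the window which contain both kinds of gates. If all its gates are generic, then at the end of the window

$$Q'\le(Q-G)_++A.\tag{A.4}$$

Under $P_\rho$, per unit of hub time, $G$ accumulates at mean rate at least $K\beta/8\ge2\lambda$, while $A$ accumulates at rate $\lambda$. So, for large $T$, we have $\mathbb E(G-A)>2$ from every initial position of the unit. By continuity and compactness, finitely many values of $T$ serve all $\rho\in[\rho_1,\rho_2]$. They do not depend on $k'$ or $J$.

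Put $\zeta:=A-G$ if all gates acting on the unit in the window are generic, and $\zeta:=TD$ otherwise. Then $|\zeta|\le TD$. For $k'$ large and $\delta$ small, independently of $J$, the conditional mean of $\zeta$ is at most $-1$.

If $Q\ge TD$, then $0\le Q'\le Q+\zeta$ by (A.4). Otherwise $Q'\le2TD$. In both cases,

$$\mathbb E[Q'^2\mid\text{past}]\le Q^2-2Q+6(TD)^2.$$

Summing over windows shows that the time average of $\mathbb EQ$ is asymptotically at most $4(TD)^2$.

*Lost source letters.* A source letter raises $r(-J)$ by one unless its vector lies in a subspace of $k'^J$ of dimension $r(-J)-r(0)$. This subspace consists of the values of the registers $-J<j\le0$ which are attainable when all other registers and all outputs vanish. If $Q<J$, it is proper, and a uniform vector belongs to it with probability at most $1/|k'|$.

Markov's inequality and (A.2) therefore give

$$\limsup_n\frac{\mathbb E(S_n-R_n)}n\le\frac1{|k'|}+\delta+\frac{4|\mathcal C|(TD)^2}{J}+CDp^2.$$

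Enlarge $k'$, decrease $\delta$, and then choose $J$, so that each term is at most $\eta P_\rho(\mathcal S^\pm)/4$. Finally, decrease $\delta$ as required in A.4. This proves Proposition 1.2. □

## References

[1] G. K. Alexopoulos. Random walks on discrete groups of polynomial volume growth. *Ann. Probab.* **30** (2002) 723–801.

[2] L. Bartholdi and A. Erschler. Poisson–Furstenberg boundary and growth of groups. *Probab. Theory Related Fields* **168** (2017) 347–372.

[3] I. Benjamini. Instability of the Liouville property for quasi-isometric graphs and manifolds of polynomial volume growth. *J. Theoret. Probab.* **4** (1991) 631–637.

[4] J. Brieussel and T. Zheng. Speed of random walks, isoperimetry and compression of finitely generated groups. *Ann. of Math.* **193** (2021) 1–105.

[5] Y. Derriennic. Quelques applications du théorème ergodique sous-additif. *Astérisque* **74** (1980) 183–201.

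[6] A. Erschler and J. Frisch. Poisson boundary of group extensions. Preprint, 2022.

[7] B. Forghani and J. Frisch. Non-stability of Liouville measures under convex combinations. arXiv:2602.01318.

[8] A. Gournay. Harmonic projections, recurrent extensions and stability of the Liouville property. arXiv:2602.00187.

[9] J. Frisch, Y. Hartman, O. Tamuz and P. Vahidi Ferdowsi. Choquet–Deny groups and the infinite conjugacy class property. *Ann. of Math.* **190** (2019) 307–320.

[10] J. T. Schwartz. Fast probabilistic algorithms for verification of polynomial identities. *J. ACM* **27** (1980) 701–717.

[11] T. Ho, M. Médard, R. Koetter, D. Karger, M. Effros, J. Shi and B. Leong. A random linear network coding approach to multicast. *IEEE Trans. Inform. Theory* **52** (2006) 4413–4430.

[12] S. Ishiwata, H. Kawabi and R. Namba. Central limit theorems for non-symmetric random walks on nilpotent covering graphs: Part I. *Electron. J. Probab.* **25** (2020).

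[13] V. A. Kaimanovich and A. M. Vershik. Random walks on discrete groups: boundary and entropy. *Ann. Probab.* **11** (1983) 457–490.

[14] A. Karlsson and F. Ledrappier. Linear drift and Poisson boundary for random walks. *Pure Appl. Math. Q.* **3** (2007) 1027–1036.

[15] S. M. Kozlov. The averaging method and walks in inhomogeneous environments. *Russian Math. Surveys* **40** (1985) 73–145.

[16] O. Lopusanschi and D. Simon. Lévy area with a drift as a renormalization limit of Markov chains on periodic graphs. *Stochastic Process. Appl.* **128** (2018) 2404–2426.

[17] T. Lyons. Instability of the Liouville property for quasi-isometric Riemannian manifolds and reversible Markov chains. *J. Differential Geom.* **26** (1987) 33–66.

[18] P. Mathieu. Carne–Varopoulos bounds for centered random walks. *Ann. Probab.* **34** (2006) 987–1011.

[19] A. Nahum, J. Ruhman, S. Vijay and J. Haah. Quantum entanglement growth under random unitary dynamics. *Phys. Rev. X* **7** (2017) 031016.
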